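\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{terminology}[theorem]{Terminology}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\rest}{\restriction}
\newcommand{\cp}{\mathrm{crit}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\rge}{\mathrm{rge}}
\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\cop}{\mathsf{cop}}
\newcommand{\ADp}{\mathsf{AD}^+}
\newcommand{\NLE}{\mathsf{NLE}}
\newcommand{\LEC}{\mathsf{LEC}}
\newcommand{\HPC}{\mathsf{HPC}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
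\newcommand{\cL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}

\begin{document}

\title{Hod Pair Capturing below a long extender}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Steel's conjectures that $L[\vec E]$-capturing and $\mathsf{Hod\ Pair\ Capturing}$ follow from $\ADp$ together with the non-existence of an iterable mouse with a long extender ($\NLE$). Consequently, in every model of $\ADp+\mathsf{AD}_\bR+\NLE+V=L(\wp(\bR))$, $\mathsf{HOD}\cap V_\Theta$ is the universe of a hod mouse and satisfies $\mathsf{GCH}$.

As in Sargsyan's approach through generic generators, we compute the powerset operation of a backgrounded construction. His two additional principles are replaced by a $\ZFC$ lemma about sequences that are amenable to an iterate of a countable model.
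\end{abstract}

\maketitle

A central aim of descriptive inner model theory is to show that the $\mathsf{HOD}$ of a model of determinacy is fine structural. The comparison theory of \cite{SteelCom} reduces this to an existence problem: the model must contain enough iteration strategies.

\begin{definition}[Steel]
Assume $\ADp$. \textbf{$L[\vec E]$-capturing} ($\LEC$) says that for every Suslin, co-Suslin $A\subseteq\bR$ there is a pure extender pair $(\M,\Sigma)$ such that $A$ is definable from parameters over $(HC,\in,\Sigma)$. $\mathsf{Hod\ Pair\ Capturing}$ ($\HPC$) is the same statement for least branch hod pairs.
\end{definition}

The mice in these pairs have only short extenders, so one expects the two principles to hold until long extenders appear.

\begin{definition}[Steel]
$\NLE$ says that no countable $\omega_1+1$-iterable mouse has a long extender on its sequence.
\end{definition}

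Steel conjectured in \cite[Chapter 1.7]{SteelCom} that $\ADp+\NLE$ implies both $\LEC$ and $\HPC$. These are also Conjectures 0.5 and 0.6 of \cite{GG}.\\

\textbf{Earlier work}\\

Forms of $\HPC$ were proved by Sargsyan below $\mathsf{AD}_\bR+$``$\Theta$ is regular'' \cite{HMMSC}, and by Sargsyan and Trang below the Largest Suslin Axiom \cite{LSA}. A proof below a Woodin cardinal that is a limit of Woodin cardinals is announced in \cite{GG}. Steel obtained the $\mathsf{HOD}$ analysis for models of $\mathsf{AD}_\bR+\NLE$ on the assumption that a larger model of $\ADp$ contains an iterable mouse with a long extender (see the introduction of \cite{ST}).

The closest earlier result is \cite[Theorem 6.3]{GG}. Assuming $\mathsf{AD}_\bR$, it derives superstrong extenders from a failure of $\LEC$. It needs two unproved principles, the $\mathsf{Direct\ Limit\ Independence\ Hypothesis}$ and $\mathsf{Bounded\ Direct\ Limits}$, as well as backgrounds with a Woodin limit of Woodin cardinals.\\

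\textbf{The goal of the paper}\\

We prove both conjectures.

\begin{theorem}\label{main}
Assume $\ADp+\NLE$. Then $\LEC$ and $\HPC$ hold.
\end{theorem}

Steel's analysis of $\mathsf{HOD}$ under $\HPC$ (see \cite[Chapter 1.7]{SteelCom}) then gives the following.

\begin{corollary}
Assume $\ADp+\mathsf{AD}_\bR+\NLE+V=L(\wp(\bR))$. Then $\mathsf{HOD}\cap V_\Theta$ is the universe of a least branch hod premouse and satisfies $\mathsf{GCH}$.
\end{corollary}

$\NLE$ allows mice with superstrong and subcompact cardinals, so it is not enough to produce these. From a failure of $\LEC$ we produce a premouse whose last extender is long, and we prove that it is iterable. Its exact form is given in Definition \ref{long}.\\

\textbf{The approach}\\

Suppose $\LEC$ fails. Then a single countable background $Q$ captures all pure extender pairs. Let $\K$ be the construction of a much stronger background. We embed $\K$ into an element of an iterate of $Q$ (Section \ref{sec:emb}). Sequences amenable to such an iterate can be recovered from the iteration tree (Section \ref{sec:amen}). This computes the powerset operation of $\K$, and it yields a background embedding $j$ whose entire short part is on the sequence of $j(\K)$ (Section \ref{sec:pow}). The long extender is derived from $j$ (Section \ref{sec:long}). Its iteration trees are simulated by trees on a short extender mouse (Section \ref{sec:iter}).

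The idea of computing the powerset operation of a construction is due to Steel and Woodin, and we follow its use in \cite{GG}. Certifying maps between hulls in order to obtain superstrong extenders goes back to \cite{JSSS} and \cite{NS}. Neeman and Steel \cite{NS} also derive long extenders from short background extenders. Section \ref{sec:iter} adapts the folklore reduction of the iterability of a sharp to that of the model it generates.

\section{Backgrounds}\label{sec:back}

This section collects the results we quote. Premice are the Jensen indexed pfs premice of \cite[Chapter 4]{SteelCom}; a summary is in \cite[Section 2]{ST}. We write $\M||\gamma$ for the passive initial segment of height $\gamma$, and $\lambda(E)$ for $i_E(\cp(E))$. The common part of a tree $\T$ is $\cop(\T)$.

\begin{terminology}
A short extender is \textbf{nice} if its strength equals its length and is inaccessible. A tree is \textbf{nice} if it uses only nice extenders. Let $\Sigma^*$ be a strategy for $P$ and let $\delta\in P$.

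We say $(P,\Sigma^*)$ \textbf{captures} $A\subseteq\bR$ at $\delta$ if there are trees $T,U\in P$ with the following property: for every $\Sigma^*$-iteration $i:P\to R$ and every $R$-generic $g\subseteq Coll(\omega,i(\delta))$, the trees $i(T)$ and $i(U)$ project in $R[g]$ to $A\cap R[g]$ and to its complement.

A normal tree $\U$ by $\Sigma^*$ of limit length, based on $V^P_\delta$, is \textbf{maximal} if $i_b(\delta)=\delta(\U)$ for $b=\Sigma^*(\U)$. Otherwise it is \textbf{short}. We also regard $\U$ as a tree on $V^P_\delta$.
\end{terminology}

\begin{theorem}[Steel, Woodin]\label{back}
Assume $\ADp$. Let $A$ be Suslin, co-Suslin and let $x\in\bR$. Then there are $P$, $(\delta_n:n<\omega)$, $\F$, $\Sigma^*$ and a formula $\phi$ such that the following hold.
\begin{enumerate}
\item $P$ is a countable hybrid mouse over $x$, $P=\bigcup_n V^P_{\delta_n}$, and $\F$ is a definable coherent class of nice extenders of $P$ witnessing that each $\delta_n$ is Woodin.
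\item $\Sigma^*$ is the canonical $(\omega_1,\omega_1)$-strategy of $P$. It is Suslin, co-Suslin, and $(P,\Sigma^*)$ captures $A$ at every $\delta_n$.
\item Let $P'$ be a $\Sigma^*$-iterate of $P$ with critical points above $\delta_0$. Then $P'$ is closed under the restriction of $\Sigma^*$ to short trees based on $V^P_{\delta_0}$, and $\phi$ defines this restriction over $P'$.
\item There are an elementary embedding $P\to P_\infty$, sending $\delta_0$ to $\delta_\infty$, and a transitive model $H$ of any prescribed finite fragment of $\ZFC$, such that:
\begin{enumerate}
\item $P_\infty\in H$ and $V^H_{\delta_\infty}=V^{P_\infty}_{\delta_\infty}$;
\item $\delta_\infty$ is Woodin in $H$, as witnessed by $\F^{P_\infty}$;
\item if $\U\in P_\infty$ is a normal tree of limit length on $V^{P_\infty}_{\delta_\infty}$ which follows $\phi$, and $\phi$ gives no branch for $\U$, then $H$ has a cofinal branch $b$ of $\U$ with $\M^\U_b=\cop(\U)$.
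\end{enumerate}
\end{enumerate}
\end{theorem}

We call such a $P$ a \textbf{background}.

\begin{remark}
Theorem \ref{back} is the analysis of $\mathsf{HOD}^{L(\bR)}$ in \cite{SW}, which we quote in relativized form. One fixes the strategy $\Psi$ of a coarse $\Gamma$-Woodin model capturing $A$, and the least level $W$ of $L(\Psi,\bR)$ satisfying a large finite fragment of $\mathsf{ZF}$. Then $P$ is the $\Psi$-mouse over $x$ whose derived model is $W$, cut at the supremum of its Woodin cardinals. The formula $\phi$ describes the $Q$-structure guided strategy, $P_\infty$ is the direct limit, and $H=\mathsf{HOD}^W_{\Psi,x}$.

Clause 4 says that $H$ is built from $P_\infty$ and its strategy for trees in $P_\infty$, and that $\delta_\infty=\Theta^W$ is Woodin in $H$ \cite{KW}. The witnessing extenders are on the sequence of $P_\infty$ by the argument of \cite{Sch}. See \cite{Trang} for the analysis carried out with strategy mice, and the coarse tuples of \cite{BS} for the relativization to a coarse $\Psi$. The version with one Woodin cardinal is \cite[Theorem 3.4]{GG}.
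\end{remark}

As in \cite{GG}, we apply the theory of constructions in \cite[Chapters 3, 4, 7 and 8]{SteelCom} to these hybrid backgrounds.

\begin{theorem}[Steel]\label{steel}
Assume $\ADp+\NLE$, and let $R$ be an iterate of a background. Let $\bC$ be the maximal pure extender construction of $V^R_{\delta_0}$, and let $\K$ be its last model.
\begin{enumerate}
\item $\K\models\ZFC$, and its height is $\delta_0^R$. Every level of $\bC$, including $\K$, forms a pure extender pair with its induced strategy.
\item Let $\N$ be the passive model reached at a limit stage $\eta$, and suppose $(\N,F)$ is a premouse. Suppose $F$ is the restriction to $[\lambda(F)]^{<\omega}\times\N$ of some $E\in\F^R$ whose length exceeds $\lambda(F)$ and the lengths of all earlier certificates. Then $(\N,F)$ is the $\eta$th level of $\bC$.
\item Suppose $\Q\lhd\K$ projects to a cardinal $\lambda$ of $\K$. Then $\Q$ is a level of $\bC$, and no later level projects below $\lambda$. From $\Q$ on, every sound level projecting to $\lambda$ is an initial segment of all later levels.
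\item Let $g\subseteq Coll(\omega,\delta^R_0)$ be $R$-generic. Let $(\N,\Sigma)$ be a pure extender pair such that $\N\models\ZFC$, $\N\in HC^{R[g]}$, and $Code(\Sigma)$ is captured over $R[g]$ at $\delta_1^R$. Then $\N$ iterates by $\Sigma$, via a $\lambda$-separated tree whose main branch does not drop, to a level of the maximal construction of $V^{R[g]}_{\delta_1}$ above $\delta^R_0$.
\end{enumerate}
\end{theorem}

We also need a special case of condensation, \cite[Theorem 4.10.10]{SteelCom}.

\begin{theorem}[Steel]\label{cond}
Let $\Q$ and $\Q'$ be sound premice that are successor levels of the $J$-hierarchy, with $\Q'$ iterable. Suppose $k:\Q\to\Q'$ is elementary, $\cp(k)=\rho_1(\Q)<\rho_1(\Q')$, and $\cp(k)$ is a cardinal of $\Q'$. Then $\Q\lhd\Q'$.
\end{theorem}

Finally, recall how the strategy of $\K$ is induced. A $\lambda$-separated tree $\cS$ on $\K$ lifts to a normal nice tree $\cS^*$ on $V_{\delta_0}$ with the same tree order. There are maps $\psi_\alpha$ from $\M^\cS_\alpha$ into levels of the construction of $\M^{\cS^*}_\alpha$. The target of $\psi_\alpha$ is the last level exactly when the branch to $\alpha$ does not drop. Moreover, $\psi_\beta(\cp(E^\cS_\alpha))=\cp(E^{\cS^*}_\alpha)$ for $\alpha<\beta$.

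\begin{lemma}\label{maximal}
Suppose $b$ is a cofinal branch of $\cS^*$ and $\M_b^{\cS^*}=\cop(\cS^*)$. Then $b$ does not drop in $\cS$, and $\M^\cS_b=\cop(\cS)$.
\end{lemma}

\begin{proof}
Since $\M^{\cS^*}_b$ is wellfounded, the lifting extends to a map $\psi_b$ on $\M^\cS_b$. The critical points of $\cS^*$ along $b$ are cofinal in $\delta(\cS^*)$, which is the height of $\M^{\cS^*}_b$. Hence $\psi_b[\delta(\cS)]$ is cofinal in that height. So the target of $\psi_b$ is the last level, and $\M^\cS_b$ has no ordinals $\geq\delta(\cS)$.
\end{proof}

\section{Amenable sequences over iterates}\label{sec:amen}

In this section we work in $\ZFC$. Fix a countable transitive $Q\models\ZFC$ and a normal nice tree $\T$ on $Q$, of any length. Let $M_\alpha$, $E_\alpha$ and $i_{\alpha,\beta}$ be its models, extenders and embeddings, and set $\lambda_\alpha=\lh(E_\alpha)$. We regard all of these as part of $\T$. The branch embeddings are cofinal, so the height of every $M_\alpha$ has cofinality $\omega$. We use three further facts.\\\\
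(1) $\wp(\lambda_\alpha)\cap M_{\alpha+1}\subseteq M_\alpha$.\\
(2) Every element of $M_{\alpha+1}$ is $i_{0,\alpha+1}(f)(a)$ for some $f\in Q$ and $a\in[\lambda_\alpha]^{<\omega}$.\\
(3) If $\beta\leq_\T\theta$ and $z\in M_\theta$, then $i_{\beta,\theta}^{-1}[z]\in M_\beta$.\\\\
Facts (1) and (2) are standard. For (3), suppose first that $M_\theta=\Ult(M_\beta,E)$ and $z=[a,f]$. Then $i_{\beta,\theta}(x)\in z$ if and only if $\{u:x\in f(u)\}\in E_a$, and $E_a\in M_\beta$ because $\cp(E)+2<\lambda_\beta$. The general case follows by induction along the branch.

\begin{definition}
A \textbf{thread} of a transitive set $M$ is a sequence $Z$ whose length $\rho$ has uncountable cofinality and such that $Z\rest\xi\in M$ for all $\xi<\rho$.
\end{definition}

\begin{theorem}\label{threads}
Let $W$ be a transitive model of $\ZFC-\mathsf{Powerset}$ with $\T\in W$. Then every thread of every model of $\T$ belongs to $W$.
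\end{theorem}

\begin{proof}
We treat the threads of $M_\theta$ by induction on $\theta$. As $Q$ is countable, it has no threads. Let $Z$ be a thread of $M_\theta$ of length $\rho$, and set $\gamma=\cf(\rho)$. Since $\gamma>\omega$, we have $\rho\in M_\theta$.\\\\
\textbf{The successor step.} Let $\theta=\alpha+1$. By (2), and because $Q$ is countable, there is a function $F\in M_\theta$ on $[\lambda_\alpha]^{<\omega}$ such that
$$D=\{\xi<\rho: Z\rest\xi\in\rge(F)\}$$
is cofinal in $\rho$. For $\xi\in D$ let $a_\xi$ be the least $a$ with $F(a)=Z\rest\xi$. Let $Z'$ be the sequence $(a_\xi:\xi\in D)$, reindexed by the order type of $D$.

Each proper initial segment of $Z'$ is definable from $F$ and some $Z\rest\xi$, so it is in $M_\theta$. It is an injective sequence from $[\lambda_\alpha]^{<\omega}$, so it is coded by a subset of $\lambda_\alpha$. By (1), $Z'$ is a thread of $M_\alpha$. Thus $Z'\in W$, and $Z=\bigcup\rge(F\circ Z')\in W$.\\\\
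\textbf{The limit step.} For $\beta<_\T\theta$ write $i_\beta=i_{\beta,\theta}$.

\begin{claim}
There is $\beta<_\T\theta$ such that for every $\xi<\rho$ there is a function $w\in M_\beta$ with $Z\rest\xi\subseteq i_\beta(w)$.
\end{claim}

\begin{proof}
If $\cf(\theta)\neq\gamma$, then a single $\rge(i_\beta)$ contains $Z\rest\xi$ for cofinally many $\xi$.

Suppose $\cf(\theta)=\gamma$. Fix increasing continuous sequences $(\beta_\eta:\eta<\gamma)$ and $(\xi_\eta:\eta<\gamma)$, cofinal in $[0,\theta)_\T$ and in $\rho$ respectively. For club many limit $\eta$, we have $Z\rest\xi_{\eta'}\in\rge(i_{\beta_\eta})$ for all $\eta'<\eta$. For such $\eta$ set
$$w_\eta=i_{\beta_\eta}^{-1}[Z\rest\xi_\eta].$$
This is a function, and it is in $M_{\beta_\eta}$ by (3). It extends the preimage of $Z\rest\xi_{\eta'}$ for each $\eta'<\eta$. Hence $Z\rest\xi_\eta\subseteq i_{\beta_\eta}(w_\eta)$.

As $M_{\beta_\eta}$ is a direct limit, $w_\eta$ has a preimage in $M_{\beta_{\eta'}}$ for some $\eta'<\eta$. By Fodor's lemma, one $\eta'$ works for unboundedly many $\eta$.
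\end{proof}

Fix $\beta$ as in the claim, large enough that $\rho=i_\beta(\bar\rho)$ for some $\bar\rho$. Set $\bar Z=i_\beta^{-1}[Z]$.

Suppose $\alpha\leq\bar\rho$ and $\sup i_\beta[\alpha]\leq\xi<\rho$, and let $w$ be given by the claim for $\xi$. Then $w\rest\alpha=\bar Z\rest\alpha$, and this function has domain $\alpha$. So $\bar Z\rest\alpha\in M_\beta$, and its image agrees with $Z$ below $\min(\xi,i_\beta(\alpha))$. Since $\xi$ can be arbitrarily large,
$$i_\beta(\bar Z\rest\alpha)=Z\rest i_\beta(\alpha).$$

If $i_\beta[\bar\rho]$ is bounded in $\rho$, we take $\alpha=\bar\rho$ and get $Z\in M_\theta$. Otherwise $\cf(\bar\rho)=\gamma$ and $\bar Z$ is a thread of $M_\beta$. Then $\bar Z\in W$, and $Z=\bigcup_{\alpha<\bar\rho}i_\beta(\bar Z\rest\alpha)\in W$.
\end{proof}

\section{Production of an embedding}\label{sec:emb}

From here to the end of Section \ref{sec:iter} we assume $\ADp+\NLE+\neg\LEC$. Fix a Suslin, co-Suslin set $A$ witnessing the failure of $\LEC$. By Wadge's lemma, $Code(\Sigma)\leq_w A$ for every pure extender pair $(\N,\Sigma)$.

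We apply Theorem \ref{back} twice. First take a background capturing $A$. Let $Q$ be its rank initial segment at its third Woodin cardinal, and let $\Lambda$ be the strategy of $Q$. Then take a background $(P,\Sigma^*)$ in which $Q$ is countable and which captures the set of codes for pairs $(\T,\alpha)$ with $\alpha\in\Lambda(\T)$.

Let $\F$, $\phi$, $P_\infty$ and $H$ be associated with $P$. Let $\K$ be the last model of the construction of $V^P_{\delta_0}$, and let $\K_\infty$ be its counterpart in $P_\infty$.

\begin{theorem}\label{embedding}
In $H$ there are a normal nice tree $\T$ on $Q$ with last model $R$, a premouse $\M\in R$, and an elementary embedding $\pi:\K_\infty\to\M$.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the strategy of $\K$ induced by $\Sigma^*$. Since $(\K,\Sigma)$ is a pure extender pair, there is a real $z$ coding $\K$ and a Wadge reduction of $Code(\Sigma)$ to $A$.

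Iterate $P$ between $\delta_0$ and $\delta_1$ to a model $P'$ over which $z$ is generic for the extender algebra $\mathbb B$ at the image of $\delta_1$. This changes neither $\K$ nor $\Sigma$.\footnote{This is why we use Woodin cardinals above $\delta_0$. Making $z$ generic at $\delta_0$ would replace $(\K,\Sigma)$ by a pair that $z$ need not code.}

By capturing and the homogeneity of the collapse, $P'$ contains the restriction of $\Lambda$ to each of its rank initial segments. In $P'$, form the Boolean valued genericity iteration of $Q$ at its first Woodin cardinal. That is, at each step use the least extender inducing an axiom which some condition in $\mathbb B$ forces the generic real to violate. The usual argument (see \cite[Section 7.2]{OIMT}) shows that this stops before stage $(|\mathbb B|^+)^{P'}$. We obtain a normal nice tree $\T\in P'$ by $\Lambda$, with last model $R$, such that $z\in R[g]$ for some $R$-generic $g\subseteq Coll(\omega,\delta_0^R)$.

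Since $z\in R[g]$, $Code(\Sigma)$ is captured over $R[g]$ at $\delta_1^R$. By Theorem \ref{steel}(4), there is a $\lambda$-separated tree $\cS$ on $\K$ by $\Sigma$ whose main branch does not drop and whose last model $\M$ is a level of a construction of $R[g]$. By homogeneity, $\M\in R$.

The extenders of $\cS$ are determined by least disagreement with $\M$. By Theorem \ref{back}(3), $P'$ can therefore reconstruct $\cS$ as long as the lifted tree is short. If the lift of $\cS\rest\xi$ is maximal, then $\M^\cS_\xi=\cop(\cS\rest\xi)$ by Lemma \ref{maximal}. In that case no further extender is available, so $\M^\cS_\xi=\M$. Thus $P'$ satisfies the following statement.\\\\
(A) There are a normal nice tree on $Q$, a premouse $\M$ in its last model, and a $\lambda$-separated tree $\cS$ on $\K$ whose lift follows $\phi$, such that one of the following holds:
\begin{itemize}
\item $\cS$ has last model $\M$ and its main branch does not drop;
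\item $\cS$ has limit length, $\cop(\cS)=\M$, and $\phi$ gives no branch for $\cS^*$.
\end{itemize}
\smallskip

By elementarity, (A) holds in $P$ and hence in $P_\infty$. In the first case we let $\pi$ be the iteration embedding. In the second case, Theorem \ref{back}(4c) and Lemma \ref{maximal} give a non-dropping branch $b\in H$ with $\M^\cS_b=\M$, and we let $\pi=i^\cS_b$.
\end{proof}

\section{Computing the powerset operation: towards superstrong extenders}\label{sec:pow}

\begin{lemma}\label{powerset}
Work in $H$ and let $\delta=\delta_\infty$. There are functions $f_\xi:\delta\to\delta$, for $\xi<\delta$, and a club $C\subseteq\delta$ such that
\begin{enumerate}
\item every $\lambda\in C$ is a cardinal closed under $f_\xi$ for all $\xi<\lambda$, and
\item if $\kappa\in C$ is inaccessible and $f:\kappa\to\kappa$ is in $\K_\infty$, then $f=f_\xi\rest\kappa$ for some $\xi<\kappa$.
\end{enumerate}
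\end{lemma}

\begin{proof}
Let $\T$, $\M$ and $\pi$ be as in Theorem \ref{embedding}, and let $\theta$ be a large regular cardinal. Fix a continuous chain $(X_\alpha:\alpha<\delta)$ of elementary substructures of $H_\theta$ of size $<\delta$, with $\alpha\subseteq X_\alpha$ and $\T,\M,\pi,\K_\infty\in X_0$. Let $(f_\xi:\xi<\delta)$ enumerate the functions from $\delta$ to $\delta$ in $\bigcup_\alpha X_\alpha$. Let $C$ be a club of cardinals $\lambda$ such that
$$X_\lambda\cap\delta=\lambda\quad\text{and}\quad X_\lambda\cap{}^\delta\delta=\{f_\xi:\xi<\lambda\}.$$
Clause 1 is immediate.

Let $\kappa$ and $f$ be as in clause 2. Let $\sigma:W\to X_\kappa$ be the inverse of the transitive collapse, and let $\sigma(\bar\T,\bar\M,\bar\pi)=(\T,\M,\pi)$. Then $\bar\T$ is a normal nice tree on $Q$, the premouse $\bar\M$ is in its last model $\bar R$, and $\bar\pi:\K_\infty||\kappa\to\bar\M$.

For $\alpha<\kappa$ we have $f\rest\alpha\in\K_\infty||\kappa$. Hence
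$$Z=\bigcup_{\alpha<\kappa}\bar\pi(f\rest\alpha)$$
is a thread of $\bar R$, as its length has cofinality $\kappa$. By Theorem \ref{threads}, $Z\in W$. Since $f(\alpha)=\beta$ if and only if $Z(\bar\pi(\alpha))=\bar\pi(\beta)$, we get $f\in W$. Thus $f=\sigma(f)\rest\kappa$, and $\sigma(f)=f_\xi$ for some $\xi<\kappa$.
\end{proof}

The next definition and lemma concern $V^P_{\delta_0}$. The lemma is first order, so it also holds in $V^{P_\infty}_{\delta_\infty}$.

\begin{definition}
Let $\kappa<\lambda<\delta_0$. A $(\kappa,\lambda)$-extender $F$ over $\K$ is \textbf{certified} if for every $\gamma\in(\lambda,\delta_0)$ there is $E\in\F$ such that
\begin{enumerate}
\item $\lh(E)>\gamma$ and $i_E(\K)||\gamma=\K||\gamma$,
\item $F=E\cap([\lambda]^{<\omega}\times\K)$, and
\item $i_E(f)[\lambda]\subseteq\lambda$ for every $f:\kappa\to\kappa$ in $\K$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{certified}
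Every certified $(\kappa,\lambda)$-extender $F$ is on the sequence of $\K$, and $\lambda(F)=\lambda$.
\end{lemma}

\begin{proof}
We use induction on $\lambda$. Take $E$ as in the definition for some $\gamma>(\lambda^+)^P$, and let $k:\Ult(\K,F)\to i_E(\K)$ be the factor map. By clause 3,
$$i_F(\kappa)=\lambda=\cp(k)\quad\text{and}\quad k(\lambda)=i_E(\kappa).$$
So $\lambda$ is a limit of cardinals of $i_E(\K)$, and hence of $\K$.

Set $\N=i_F(\K||(\kappa^+)^\K)$. Its largest cardinal is $\lambda$, and cofinally many $\Q\lhd\N$ are successor levels with $\rho_1(\Q)=\lambda$. For such a $\Q$, the premouse $k(\Q)$ is an initial segment of $i_E(\K)$, so it is iterable. Theorem \ref{cond} gives $\Q\lhd k(\Q)$. As the height of $\Q$ is less than $\gamma$, we get $\Q\lhd\K$. By Theorem \ref{steel}(3), these $\Q$ are levels of the construction, and $\N$ is the passive model reached at the supremum $\eta$ of their stages.

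Every whole proper initial segment $F\rest\lambda'$ of $F$ is certified. By induction it is on the sequence of $\K$, with index below $\lambda$. Thus $(\N,F)$ satisfies the Jensen initial segment condition and is a premouse. Since $F$ has arbitrarily long certificates, Theorem \ref{steel}(2) shows that $(\N,F)$ is the $\eta$th level.

Every element of $\N$ has the form $i_F(f)(a)$ with $f,a\in\N||\lambda$. So $(\N,F)$ is the $\Sigma_1$-hull of $\lambda$. By Theorem \ref{steel}(3) it does not project below $\lambda$. It is therefore its own core, and by the same clause it is an initial segment of $\K$.
\end{proof}

\begin{theorem}\label{superstrong}
There is $E\in\F\cap V^P_{\delta_0}$ such that, with $j=i_E$ and $\kappa=\cp(E)$,
\begin{enumerate}
\item $\K$ and $j(\K)$ agree below an inaccessible cardinal of $P$ greater than $\kappa$, and
\item the $(\kappa,j(\kappa))$-extender derived from $j\rest\K$ is on the sequence of $j(\K)$.
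\end{enumerate}
\end{theorem}

\begin{proof}
The statement is first order over $V^P_{\delta_0}$, so it is enough to prove it for $P_\infty$. Work in $H$, and write $\delta$, $\K$ and $\F$ for the objects of $P_\infty$. Let $\vec f=(f_\xi:\xi<\delta)$ and $C$ be as in Lemma \ref{powerset}, and let $D\subseteq V_\delta$ code $(\vec f,C,\K)$.

Let $S$ be the set of $\kappa<\delta$ such that for every $\gamma<\delta$ some $E\in\F$ satisfies
$$\cp(E)=\kappa,\qquad\lh(E)>\gamma,\qquad i_E(D)\cap V_\gamma=D\cap V_\gamma.$$
Every member of $S$ is an inaccessible element of $C$.

Let $\kappa\in S$, let $\lambda\in C$ be greater than $\kappa$, and let $E$ be as above for some large $\gamma>\lambda$. If $f:\kappa\to\kappa$ is in $\K$, then $f=f_\xi\rest\kappa$ for some $\xi<\kappa$, and so $i_E(f)\rest\lambda=f_\xi\rest\lambda$. It follows that $\lambda$ is closed under $i_E(f)$. It also follows that $E\cap([\lambda]^{<\omega}\times\K)$ does not depend on $E$. This extender is therefore certified, and Lemma \ref{certified} gives the following.\\\\
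(B) For all $\kappa\in S$ and all $\lambda\in C$ above $\kappa$, there is a total extender $F$ on the sequence of $\K$ with $\cp(F)=\kappa$ and $\lambda(F)=\lambda$, such that $i_F(f_\xi\rest\kappa)=f_\xi\rest\lambda$ whenever $\xi<\kappa$ and $f_\xi\rest\kappa\in\K$.\\

Now apply Woodinness to the pair $(D,S)$. We get $\kappa\in S$ and $E\in\F$ with critical point $\kappa$ such that $j=i_E$ satisfies clause 1 and $\kappa\in j(S)$. Also $j(\kappa)\in j(C)$.

Apply (B) in the ultrapower of $(V_\delta,D,S)$ to $\kappa$ and $j(\kappa)$. This gives an extender $F$ on the sequence of $j(\K)$ with $\cp(F)=\kappa$ and $\lambda(F)=j(\kappa)$. Every $f:\kappa\to\kappa$ in $\K$ is $f_\xi\rest\kappa=j(\vec f)_\xi\rest\kappa$ for some $\xi<\kappa$, and so
$$i_F(f)=j(\vec f)_\xi\rest j(\kappa)=j(f).$$
Thus $F$ is the extender in clause 2.
\end{proof}

\section{Production of a long extender}\label{sec:long}

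We need only the simplest of the long extender premice considered in \cite{NS}: those with a single long extender, which has a single long generator.

\begin{definition}\label{long}
A \textbf{long premouse} is a structure $\M=(\N,G)$, where $\N$ is a passive premouse with a largest cardinal $\lambda$ and $G$ is an extender over $\N$, such that, with $\kappa=\cp(G)$,
\begin{enumerate}
\item $i_G(\kappa)=\lambda$ and $\N=\Ult_0(\N,G)||i_G((\kappa^+)^\N)$,
\item the short part $F=G\rest\lambda$ is on the sequence of $\N$, with index $\nu=\sup i_G[(\kappa^+)^\N]$, and
\item $\nu$ is a generator of $G$, and it is the only one that is $\geq\lambda$.
\end{enumerate}
We write $\kappa(\M)$, $\lambda(\M)$ and $\nu(\M)$ for these ordinals. The index of $G$ is the height of $\N$.
\end{definition}

We recall how $G$ is coded; successors are computed in $\N$. The measures of $G$ live on $[\kappa^+]^{<\omega}$. For $\zeta<\kappa^{++}$, consider the \textbf{fragment}
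$$G^\zeta=G\cap([\lambda\cup\{\nu\}]^{<\omega}\times\N||\zeta).$$
If $h\in\N$ maps $\kappa^+$ onto $\N||\zeta$, then $(a,h(\xi))\in G$ if and only if $a\in i_G(h)(i_F(\xi))$. So $G^\zeta$ is in the ultrapower, and hence in $\N$. Every subset of $\lambda$ in $\N$ can be read off from some fragment, so the fragments are cofinal in $\N$.

The set of fragments is thus an amenable predicate, and we use it as the code of $G$, together with constants for $\kappa$, $\lambda$ and $\nu$. The conditions of Definition \ref{long} can be checked fragment by fragment. So, as for short extenders, they pass to $\Sigma_1$-elementary substructures. They are also preserved by cofinal $\Sigma_0$-embeddings $e$ that are continuous at $\kappa^{++}$, where $e(G)=\bigcup_\zeta e(G^\zeta)$.

Fix $E$, $j$ and $\kappa$ as in Theorem \ref{superstrong}. Let $F$ be the extender in clause 2 of that theorem, let $\nu$ be its index, and set $\lambda=j(\kappa)$. With $\kappa^+$ computed in $\K$, the maps $i_F$ and $j$ agree on $\K||\kappa^+$. So $\nu=\sup j[\kappa^+]$. As $\nu$ is an index on the sequence of $j(\K)$, we have $\nu<j(\kappa^+)$. Set
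$$G=\{(a,X): a\in[\lambda\cup\{\nu\}]^{<\omega},\ X\in\K\cap\wp([\kappa^+]^{|a|}),\ a\in j(X)\},$$
and let $\N=i_G^\K(\K||\kappa^+)$.

\begin{lemma}
$\M=(\N,G)$ is a long premouse, and $\M\in P$.
\end{lemma}

\begin{proof}
The definition of $\M$ takes place in $P$. Let $k:\Ult(\K,G)\to j(\K)$ be the factor map. It is the identity on $\lambda+1$, and hence on $\N$. Its range contains $\nu$. So $\N=j(\K)||\gamma$ for some $\gamma>\nu$, which gives clause 2 of Definition \ref{long}.

By Theorem \ref{superstrong}(1), $\N$ and $\K$ have the same subsets of $\kappa^+$. Their ultrapowers by $G$ therefore agree through $i_G(\kappa^+)$, which gives clause 1.

The ordinals below $j(\kappa^+)$ of the form $j(f)(a)$, with $f\in\K$ and $a\in[\lambda]^{<\omega}$, are exactly the ordinals below $\nu$. This gives clause 3.
\end{proof}

Let $\B_0$ be the transitive collapse of the $\Sigma_1$-hull of $\emptyset$ in $\M$, and let $\sigma_0:\B_0\to\M$ be the inverse of the collapse. Then $\B_0$ is a countable long premouse which is sound and projects to $\omega$.\footnote{In particular, the space of its long extender is not a projectum.}

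\section{Iterability}\label{sec:iter}

A normal tree $\T$ on $\B_0$ uses extenders with increasing indices, and applies $E_\alpha$ to the least model $\M_\beta$ with $\cp(E_\alpha)<\lambda(E_\beta)$.\footnote{Since $\lambda(E_\beta)$ is a limit cardinal in the later models, for a long $E_\alpha$ this is also the least $\beta$ such that the domain of $E_\alpha$ lies below $\lambda(E_\beta)$.} Along non-dropping branches the ultrapowers have degree $0$. A model on a dropping branch is an ordinary premouse, and is treated as usual.

\begin{theorem}\label{iterable}
$\B_0$ is $\omega_1+1$-iterable.
\end{theorem}

\subsection{The linear iteration}

Let $(\B_\eta,j_{\eta,\eta'})$, for countable $\eta\leq\eta'$, be the linear iteration of $\B_0$ by its last extender. Write $\B_\eta=(\N_\eta,G_\eta)$ and $\kappa_\eta=\kappa(\B_\eta)$. Let $j^*_{\eta,\eta'}$ be the maps of the linear iteration of $P$ by $E$, which is by $\Sigma^*$.

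The last extender of $j^*_{0,\eta}(\M)$ is derived from $j^*_{\eta,\eta+1}$. We can therefore define $\Sigma_0$-elementary maps $\sigma_\eta:\B_\eta\to j^*_{0,\eta}(\M)$ by
$$\sigma_{\eta+1}\big(j_{\eta,\eta+1}(f)(a)\big)=j^*_{\eta,\eta+1}(\sigma_\eta(f))(\sigma_\eta(a)),$$
taking direct limits at limit stages. In particular, every $\B_\eta$ is wellfounded.

Fix a countable limit ordinal $\theta$ and set $\cL=\N_\theta||\kappa_\theta$. This is a short extender premouse satisfying $\ZFC$. The map $\sigma_\theta$ embeds it elementarily into $j^*_{0,\theta}(\K||\kappa)$, which is iterable by Theorem \ref{steel}(1). Let $\Omega$ be the pullback strategy for $\cL$.

For $\eta<\theta$ we have $\lambda(\B_\eta)=\kappa_{\eta+1}$ and $\N_\eta=\cL||(\kappa_{\eta+1}^+)^\cL$. A non-dropping iteration map $i:\cL\to\cL'$ is continuous at successor cardinals. Hence
$$i(\B_\eta)=\Big(i(\N_\eta),\ \bigcup_\zeta i(G_\eta^\zeta)\Big)$$
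is a long premouse.

We say $i$ is \textbf{$\eta$-bounded} if every element of $\cL'$ is $i(f)(a)$ for some $f\in\cL$ and $a\in[i(\kappa_\eta)]^{<\omega}$. For elements of $i(\N_\eta)$ we can then take $f\in\N_\eta$, because the height of $\N_\eta$ is regular in $\cL$. For such an $i$, and for $\eta\leq\eta'<\theta$, define $j^i_{\eta,\eta'}:i(\B_\eta)\to i(\B_{\eta'})$ by
$$j^i_{\eta,\eta'}\big(i(f)(a)\big)=i(j_{\eta,\eta'}(f))(a).$$

\begin{lemma}\label{commute}
Suppose $i$ is $\eta$-bounded. Then the models $i(\B_{\eta'})$, for $\eta\leq\eta'<\theta$, with the maps $j^i$, form the linear iteration of $i(\B_\eta)$ by its last extender. If $e\circ i$ is also an $\eta$-bounded iteration map, then $e\circ j^i_{\eta,\eta'}=j^{e\circ i}_{\eta,\eta'}\circ e$.
\end{lemma}

\begin{proof}
If $f$ has domain $[\kappa_\eta]^n$, then $j_{\eta,\eta'}(f)\rest[\kappa_\eta]^n=j_{\eta,\eta'}\circ f$. So the maps are well defined and $\Sigma_0$-elementary by \L o\'s's theorem. The defining formula shows that they commute with each other and with $e$, and that they send fragments cofinally to fragments.

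Write $j'=j_{\eta,\eta+1}$. Suppose $X=i(f)(a)$ is measured by $i(G_\eta)$, with $f$ taking values in $\N_\eta||\zeta$. For all $u$ and all finite sets $c$ of generators, $c\in j'(f(u))$ if and only if $(c,f(u))\in G_\eta^\zeta$. Applying $i$, we see that $i(G_\eta)$ is derived from $j^i_{\eta,\eta+1}$.

Every element of $i(\N_{\eta+1})$ is $i(h)(a)$, where $a\in[i(\kappa_\eta)]^{<\omega}$ and $h=j'(g)(c)$ for some finite set $c$ of generators of $G_\eta$. It therefore equals $j^i_{\eta,\eta+1}(i(g))(i(c))(a)$. So $j^i_{\eta,\eta+1}$ is the ultrapower map. Later successor steps are the same, since $i$ is $\eta'$-bounded for all $\eta'\geq\eta$.

Finally, let $\eta'>\eta$ be a limit and let $i(h)(a)\in i(\N_{\eta'})$, with $a$ as above. Then $h\in\rge(j_{\eta'',\eta'})$ for some $\eta''\in(\eta,\eta')$, and so $i(h)(a)\in\rge(j^i_{\eta'',\eta'})$.
\end{proof}

\subsection{The simulation}

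Let $\T$ be a normal tree on $\B_0$, with models $\M_\gamma$ and extenders $E_\gamma$. We say $\gamma$ is \textbf{fresh} if $[0,\gamma]_\T$ does not drop and $\lambda(E_\xi)\leq\kappa(\M_\gamma)$ for all $\xi<\gamma$.

\begin{lemma}\label{fresh}
Suppose $[0,\alpha]_\T$ does not drop. Then its fresh nodes form an initial segment with a largest element $\beta$. Either $\beta=\alpha$ or $\cp(i^\T_{\beta,\alpha})>\kappa(\M_\beta)$. If $E_\alpha$ is long, then it is applied to $\M_\beta$ without a drop, and $\alpha+1$ is fresh.
\end{lemma}

\begin{proof}
The node $0$ is fresh, and so is any limit of fresh nodes on the branch. Suppose $\xi$ is fresh and $E'$ is the next extender on the branch. If $\cp(E')\leq\kappa(\M_\xi)$, then $i_{E'}(\kappa(\M_\xi))\geq\lambda(E')$, and the next node is fresh. Otherwise $\kappa(\M_\xi)$ is never moved again, because critical points increase along the branch, and no later node is fresh. This proves the first two assertions.

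Thus $\kappa(\M_\alpha)=\kappa(\M_\beta)$. This ordinal is at least $\lambda(E_\xi)$ for all $\xi<\beta$, and if $E_\alpha$ is long it is less than $\lambda(E_\beta)$. Since critical points are inaccessible, $\M_\alpha$ and $\M_\beta$ have the same subsets of its successor. So $E_\alpha$ is applied to $\M_\beta$ without a drop, and $\kappa(\M_{\alpha+1})=\lambda(E_\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iterable}]
We first describe a strategy $\Gamma_\theta$ for trees $\T$ of length $<\theta$. Along with $\T$ we build a padded tree $\U$ on $\cL$ by $\Omega$, with models $\cL_\gamma$.
\begin{itemize}
\item If $E_\alpha$ is short, then $\U$ uses $E_\alpha$, and $\alpha+1$ has the same predecessor in both trees.
\item If $E_\alpha$ is long, then $\U$ pads: the $\U$-predecessor of $\alpha+1$ is $\alpha$, and $\cL_{\alpha+1}=\cL_\alpha$.
\end{itemize}
With the padding removed, $\U$ is normal. Let $\eta_\gamma\leq\gamma$ be the order type of the set of paddings on $[0,\gamma]_\U$, and write $i_\gamma=i^\U_{0,\gamma}$. We maintain the following.\\\\
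(1) If $\beta<_\T\gamma$ then $\beta<_\U\gamma$. The converse holds if $\beta$ is fresh, or if there is no padding on $(\beta,\gamma]_\U$.\\
(2) $[0,\gamma]_\T$ drops if and only if $[0,\gamma]_\U$ drops. In that case $\M_\gamma=\cL_\gamma$, with the same degree.\\
(3) If there is no drop, then $\M_\gamma=i_\gamma(\B_{\eta_\gamma})$, and for $\beta<_\T\gamma$,
$$i^\T_{\beta,\gamma}=i^\U_{\beta,\gamma}\circ j^{i_\beta}_{\eta_\beta,\eta_\gamma}.$$
Here either $\eta_\beta=\eta_\gamma$ and the last map is the identity, or $\beta$ is fresh.\\

If $\beta$ is fresh, the generators of $i_\beta$ lie below $\kappa(\M_\beta)=i_\beta(\kappa_{\eta_\beta})$. So $i_\beta$ is $\eta_\beta$-bounded, and (3) makes sense.\\\\
\textbf{A short extender.} Suppose $E_\alpha$ is short and is applied to $\M_\beta$. If the branch to $\beta$ drops, the two trees do the same thing. Otherwise the passive part of $\M_\beta$ is $\cL_\beta||\tau$ for a regular cardinal $\tau>\cp(E_\alpha)$ of $\cL_\beta$. So either both trees drop to the same level, or neither drops. In the latter case the two models have the same functions from $\cp(E_\alpha)$ into $\M_\beta$, and hence $\M_{\alpha+1}=i^\U_{\beta,\alpha+1}(\M_\beta)$. Thus (1)--(3) persist.\\\\
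\textbf{A long extender.} Suppose $E_\alpha$ is long, and let $\beta$ be as in Lemma \ref{fresh}. If $\beta<\alpha$, then the first extender on $(\beta,\alpha]_\T$ is short and leads to a node that is not fresh. So by (3), $\eta_\alpha=\eta_\beta$. Call this ordinal $\eta$, and set
$$e=i^\U_{\beta,\alpha}\quad\text{and}\quad j'=j^{i_\beta}_{\eta,\eta+1}.$$
We claim that $e\circ j':\M_\beta\to i_\alpha(\B_{\eta+1})$ is the ultrapower map by $E_\alpha$.

By Lemma \ref{commute}, $j'$ is the ultrapower map by the last extender of $\M_\beta$. The map $e$ sends the fragments of this extender to those of $E_\alpha$, and it fixes the sets they measure. So $E_\alpha$ is derived from $e\circ j'$.

The generators of $e$ lie below $\lambda(\M_\alpha)$. Hence every element of $i_\alpha(\N_{\eta+1})$ is $e(h)(a)$ with $h\in i_\beta(\N_{\eta+1})$ and $a\in[\lambda(\M_\alpha)]^{<\omega}$. Write $h=j'(g)(c)$, with $c$ a finite subset of $\lambda(\M_\beta)\cup\{\nu(\M_\beta)\}$. Then
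$$e(h)(a)=(e\circ j')(g)(e(c))(a).$$
This proves the claim.

The claim gives (3) for the pair $(\beta,\alpha+1)$. The earlier nodes of $[0,\beta]_\T$ are fresh, and for them (3) follows from the commutativity in Lemma \ref{commute}. Every fresh node of $[0,\alpha]_\U$ is on $[0,\alpha]_\T$, and hence on $[0,\beta]_\T$. So (1) persists, and (2) is clear.\\\\
\textbf{The limit step.} Let $\gamma$ be a limit. Let $c$ be the cofinal branch of $\U\rest\gamma$ given by $\Omega$, or the unique one if $\U\rest\gamma$ ends with paddings.

Suppose the paddings on $c$ are bounded. By (1), a tail of $c$ is a $\T$-chain. Along it the embeddings of $\T$ are restrictions of those of $\U$. We let $\T$ choose the branch generated by this tail, and (1)--(3) persist.

Suppose the paddings on $c$ are cofinal. Then $c$ does not drop. The nodes $\alpha+1\in c$ with $E_\alpha$ long are fresh, so by (1) they generate a cofinal branch $b\subseteq c$ of $\T$. All nodes of $b$ are fresh. We let $\T$ choose $b$. By Lemma \ref{commute}, the maps
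$$i^\U_{\beta,\gamma}\circ j^{i_\beta}_{\eta_\beta,\eta_\gamma}:\M_\beta\to i_\gamma(\B_{\eta_\gamma}),\qquad\beta\in b,$$
commute with the embeddings along $b$.

It remains to see that their ranges cover the target. An element $x$ of the target is $i^\U_{\beta,\gamma}(y)$ for some $\beta\in b$. By Lemma \ref{commute}, $y=j^{i_\beta}_{\eta_{\beta'},\eta_\gamma}(y')$ for some later $\beta'\in b$. Then $x$ is the image of $i^\U_{\beta,\beta'}(y')\in\M_{\beta'}$. So $\M^\T_b=i_\gamma(\B_{\eta_\gamma})$, and (1)--(3) persist.\\

This defines $\Gamma_\theta$, uniformly in $\theta$, and by (2) and (3) all its models are wellfounded. Under $\mathsf{AD}$ the club filter on $\omega_1$ is a countably complete ultrafilter. So we obtain an $\omega_1$-strategy by setting $\Gamma(\T)=b$ if $\Gamma_\theta(\T)=b$ for club many $\theta$. Since $\omega_1$ is measurable, $\Gamma$ extends to an $\omega_1+1$-strategy.
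\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\LEC$ fails, then $\B_0$ is a countable $\omega_1+1$-iterable mouse whose last extender is long, contrary to $\NLE$. So $\LEC$ holds. By a theorem of Steel (see \cite[Chapter 1.7]{SteelCom}), $\ADp+\LEC$ implies $\HPC$.
\end{proof}

\section{Concluding remarks}

The failure of $\LEC$ was used only once, to choose $Q$ before choosing $P$. In \cite{GG}, the two additional principles serve to place the direct limits of all generic generators in one bounded, definable hierarchy. Theorem \ref{embedding} asks for less, namely an embedding of a single construction into some iterate of a fixed countable model. Theorem \ref{threads} shows that this is enough. We do not prove the comparison theorem for generic generators conjectured at the end of \cite{GG}.

Theorem \ref{threads} involves no fine structure, and Lemma \ref{powerset} uses very little about $\K$. It is natural to ask whether they give capturing theorems for mice with long extenders, once a comparison theory for the corresponding pairs is available.

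\end{document}
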